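\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\out}[1]{[\![#1]\!]}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}

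\title{A microscopic derivation of the linearized quantum\\ Boltzmann equation for all kinetic times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine time-dependent equilibrium correlation functions of a weakly interacting Bose gas on $\Z^d$, $d\ge3$, in the thermodynamic limit and at times of order $\lambda^{-2}$, where $\lambda$ is the coupling constant. The covariance of the Wigner function converges to the solution of the linearized Boltzmann--Nordheim equation, and the two-point function of the field decays at the rate given by Fermi's golden rule. Both statements hold for arbitrarily large kinetic times, at every positive temperature and every negative chemical potential. They are uniform in the classical field limit and include the cubic nonlinear Schr\"odinger equation. The main step is a space-time bound for the hierarchy of cumulants on the kinetic time scale. We deduce it from the stationarity of the Gibbs state by an iteration over time scales.
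\end{abstract}

\section{Setup and main result}

The time-dependent correlation functions of a Gibbs state describe the evolution of small disturbances of thermal equilibrium. Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS} proved that those of a one-dimensional Bose gas converge, in the classical field limit, to those of the cubic nonlinear Schr\"odinger equation (NLS). Finite lattices had been treated in \cite{Kn}, and the renormalized Hartree equation in two and three dimensions was recently treated in \cite{NZZ}. These results concern confined systems and bounded times. They identify two families of correlation functions with each other, and leave open how either of them behaves.

In an extended non-integrable system the correlations should decay. For a weak interaction of strength $\lambda$, kinetic theory predicts that they do so at times of order $\lambda^{-2}$, according to the linearization of the quantum Boltzmann equation of Nordheim \cite{No} and Uehling and Uhlenbeck \cite{UU}. This prediction is discussed in detail in \cite{LS09}. We prove it here for the Bose gas on the lattice.

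For interacting quantum gases, the earlier derivations of Boltzmann equations known to us hold term by term in perturbation theory \cite{Hu,BCEP,LS09}, rest on assumptions about the evolved state \cite{ESY,CH}, or exhibit the collisions as a small correction \cite{CHo}. The closest complete result is classical. Lukkarinen and Spohn \cite{LS11} obtained the decay of the two-point function of the field for the lattice NLS in its Gibbs state, for $d\ge4$ and short kinetic times. Deng and Hani \cite{DH1,DH2} derived the nonlinear wave kinetic equation, also for long times, from the classical NLS on a large torus. For hard spheres, the linearized Boltzmann equation was derived for short times in \cite{BLLS} and for all times in \cite{BGSS}. For one quantum particle in a random potential, see \cite{EY}.

Throughout, we fix $d\ge3$, $\kappa>0$ and $\tau_0>0$. On $\Lambda=(\Z/L\Z)^d$ we consider the one-body Hamiltonian $h:=-\Delta+\kappa$. Its symbol is
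\[
\omega(p):=\kappa+2\sum_{i=1}^d(1-\cos p^i),\qquad p\in\T^d:=(\R/2\pi\Z)^d .
\]
We write $\hat f(p)=\sum_xf(x)\ee^{-\ii p\cdot x}$ and denote by $\dd p$ the normalized Lebesgue measure on $\T^d$. For large $L$, finitely supported functions on $\Z^d$ are regarded as functions on $\Lambda$.

\subsection{The quantum problem}
We use the scaling of \cite{FKSS}. Let $b_x^*,b_x$ be the bosonic creation and annihilation operators over $\ell^2(\Lambda)$. For $\tau\in[\tau_0,\infty)$ and $\lambda>0$ put $\phi(x):=\tau^{-1/2}b_x$ and
\begin{equation}\label{H}
H:=\sum_{x,y}\phi^*(x)\,h(x,y)\,\phi(y)+\frac\lambda2\sum_x\phi^*(x)^2\phi(x)^2 .
\end{equation}
The state and the time evolution are
\[
\rho(\mathcal A):=\frac{\tr(\mathcal A\,\ee^{-H})}{\tr \ee^{-H}},\qquad
\Psi^t\mathcal A:=\ee^{\ii t\tau H}\mathcal A\,\ee^{-\ii t\tau H}.
\]
Thus $\tau H$ is the Bose--Hubbard Hamiltonian with chemical potential $-\kappa$ and on-site repulsion $\lambda/\tau$, and $\rho$ is its Gibbs state at temperature $\tau$. We set $\nu:=1/\tau$ and $\varrho:=\rho(\phi^*(0)\phi(0))$.

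\subsection{The classical problem}
We also allow $\tau=\infty$, that is $\nu=0$. In this case $\phi\in\mathbb C^\Lambda$ and $\phi^*=\bar\phi$. The state $\rho$ is the expectation for the probability measure proportional to $\ee^{-H}\dd\phi$, and $\Psi^t$ is composition with the flow of
\begin{equation}\label{NLS}
\ii\partial_t\phi=h\phi+\lambda|\phi|^2\phi .
\end{equation}
All formulas below extend to $\nu=0$ by continuity.

\subsection{The kinetic equation}
Define
\[
n(p):=\frac{\nu}{\ee^{\nu\omega(p)}-1},\qquad \tilde n(p):=n(p)+\nu .
\]
Given $p,p_1,p_2\in\T^d$, put $p_3:=p_1+p_2-p$. A subscript $j$ on a function means evaluation at $p_j$, and a function without subscript is evaluated at $p$. Let
\[
E:=\omega_1+\omega_2-\omega_3-\omega,\qquad w:=(n_1+n_2+\nu)\,n_3-n_1n_2 .
\]
The \emph{self-energy} $\Gamma$ and the \emph{linearized collision operator} $\cL$ are
\begin{align}
\Gamma(p)&:=2\int_0^\infty\dd r\int\dd p_1\,\dd p_2\;\ee^{\ii rE}\,w,\label{Gamma}\\
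(\cL G)(p)&:=2\int_{-\infty}^\infty\dd r\int\dd p_1\,\dd p_2\;\ee^{\ii rE}\,w\,(G+G_3-G_1-G_2).\label{L}
\end{align}
The $r$-integrals converge uniformly in $p$ and in the operator norm of $L^2(\T^d)$, respectively; see Lemma \ref{triples} below. They produce the factor $2\pi\delta(E)$. Since $w=n_1n_2\tilde n_3(\ee^{\nu(\omega+E)}-1)/\nu$, we have $w=n_1n_2\tilde n_3/n$ when $E=0$. Hence $\re\Gamma$ is the golden rule rate, and $\cL$ is symmetric and nonnegative on $L^2(n\tilde n\,\dd p)$. The substitution $F=n+n\tilde nG$ in the \emph{Boltzmann--Nordheim equation}
\begin{equation}\label{BN}
\partial_tF+\nabla\omega\cdot\nabla_XF=4\pi\int\dd p_1\,\dd p_2\;\delta(E)\,\big[(F+F_3+\nu)F_1F_2-(F_1+F_2+\nu)FF_3\big]
\end{equation}
gives $\partial_tG+\nabla\omega\cdot\nabla_XG=-\cL G$ to first order. Observables evolve by the adjoint semigroup $\ee^{t(\nabla\omega\cdot\nabla_X-\cL)}$.

\subsection{Statement of the main results}
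For quantities that depend on $\lambda,L,\tau,t$ we write $a\simeq a'$ if, for every $T>0$,
\[
\lim_{\lambda\to0}\ \sup_{\tau\in[\tau_0,\infty]}\ \sup_{0\le t\le T}\ \limsup_{L\to\infty}|a-a'|=0 .
\]
A \emph{test function} is a finite sum $G(X,p)=\sum_{y\in\Z^d}G^y(X)\ee^{-\ii p\cdot y}$ with $G^y\in C_c^\infty(\R^d)$. The corresponding fluctuation of the Wigner function, on the length scale $\lambda^{-2}$ of the mean free path, is
\[
\zeta(G):=\lambda^d\sum_{x,y}G^y(\lambda^2x)\Big(\phi^*(x+y)\phi(x)-\rho\big(\phi^*(x+y)\phi(x)\big)\Big).
\]

\begin{theorem}[The linearized quantum Boltzmann equation]\label{main1}
For all test functions $G,G'$,
\[
\rho\Big(\zeta(G')^*\,\Psi^{t/\lambda^2}\zeta(G)\Big)\;\simeq\;\int_{\R^d}\dd X\int\dd p\;n\tilde n\;\overline{G'}\;\ee^{t(\nabla\omega\cdot\nabla_X-\cL)}G .
\]
\end{theorem}

\begin{theorem}[Decay of the two-point function of the field]\label{main2}
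Let $f,f':\Z^d\to\mathbb C$ be finitely supported. Put $\phi^*(f):=\sum_xf(x)\phi^*(x)$ and $\phi(f):=\phi^*(f)^*$. Then
\[
\rho\Big(\phi(f')\,\Psi^{t/\lambda^2}\phi^*(f)\Big)\;\simeq\;\int\dd p\;\tilde n\;\overline{\hat f'}\,\hat f\;\ee^{\ii t\lambda^{-2}(\omega+2\lambda\varrho)}\,\ee^{-t\Gamma}.
\]
\end{theorem}

\begin{remark}
To our knowledge, both theorems are new for $\tau<\infty$, even for small $t$. For $\tau=\infty$, Theorem \ref{main2} extends the nearest-neighbour case of \cite{LS11} to $d=3$ and to all kinetic times, and Theorem \ref{main1} derives the linearized wave kinetic equation from \eqref{NLS}. By the uniformity in $\tau$, the kinetic limit commutes with the classical field limit.
\end{remark}

\begin{remark}
The proof relies on the stationarity of $\rho$. It does not give the nonlinear equation \eqref{BN} far from equilibrium. The assumption $\kappa>0$ excludes a condensate.
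\end{remark}

\subsubsection*{Conventions}
Constants $C,C_0,C_1,\dots$ depend only on $d,\kappa,\tau_0$ and on the parameters displayed. The coupling $\lambda$ is always small. We write $\jp t:=1+|t|$. Scalar products are linear in the second argument. An unlabelled norm is the Hilbert space norm or the operator norm.

\section{Strategy of the proof}

We rewrite the dynamics as a linear hierarchy on an auxiliary Fock space. For $\xi=(x,\sigma)\in\Lambda\times\{\pm\}$ put $\bar\xi:=(x,-\sigma)$. Let $z_\xi$ be commuting variables. Let $\Op$ send a polynomial in these variables to the normal ordered operator obtained from $z_{(x,+)}\mapsto\phi^*(x)$ and $z_{(x,-)}\mapsto\phi(x)$. Put $\E P:=\rho(\Op P)$ and $z(f):=\sum_\xi f_\xi z_\xi$, and define the formal power series
\[
\Phi(f):=\log\E\,\ee^{z(f)}=\sum_{m\ge2}\frac1{m!}\sum_{\xi_1,\dots,\xi_m}c_m(\xi_1,\dots,\xi_m)f_{\xi_1}\cdots f_{\xi_m}.
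\]
The \emph{cumulants} $c_m$ are translation invariant and vanish unless $\sum_j\sigma_j=0$. The function $c(x-y):=\rho(\phi^*(x)\phi(y))$ is real and even, and we put $n_\lambda:=\hat c$.

Let $\F=\bigoplus_m\F_m$ be the bosonic Fock space over $\ell^2(\Lambda\times\{\pm\})$, with operators $\sa_\xi^*,\sa_\xi$ and vacuum $|0\rangle$. We use the same notation for $\Lambda=\Z^d$. The $m$ arguments of a vector in $\F_m$ are called \emph{legs}. Leg $j$ has a sign $\sigma_j$, a position $x_j$ and a Fourier variable $p_j$. Define a linear map $J$ from kernels to observables by
\begin{equation}\label{J}
J\,\ee^{\sum_\xi f_\xi\sa^*_\xi}|0\rangle:=\Op\ee^{z(f)-\Phi(f)},
\end{equation}
order by order in $f$. These are the Wick polynomials of the \emph{interacting} state, as in \cite{LM}. In particular, $\phi^*(f)\in J\F_1$ and $\zeta(G)\in J\F_2$.

With $\tilde\sa_{(x,\sigma)}:=\sum_yc(x-y)\sa_{(y,\sigma)}$ we define
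\begin{equation}\label{AVW}
\begin{aligned}
A&:=\sum_\xi\sigma\,\sa_\xi^*\sa_\xi^*\sa_{\bar\xi}^*\,\sa_\xi,\qquad
V:=\sum_\xi\sigma\Big(\sa_\xi^*\sa_\xi^*\big(\tilde\sa_\xi+\tfrac\nu2\sa_\xi\big)\sa_\xi+2\,\sa_\xi^*\sa_{\bar\xi}^*\,\tilde\sa_{\bar\xi}\sa_\xi\Big),\\
W&:=\sum_\xi\sigma\,\sa_\xi^*\Big(2\,\sa_\xi\tilde\sa_\xi\tilde\sa_{\bar\xi}+\nu\,\sa_\xi\sa_\xi\tilde\sa_{\bar\xi}-\tilde\sa_\xi\tilde\sa_\xi\sa_{\bar\xi}\Big).
\end{aligned}
\end{equation}
Thus $A$ splits one leg into three, $V$ scatters two legs, and $W$ merges three legs into one. Let $\Omega$ be multiplication by $\sum_j\sigma_j(\omega(p_j)+2\lambda\varrho)$, and put $U(t):=\ee^{\ii t\Omega}$. Let $\sN$ be multiplication by $\prod_{\sigma_j=+}\tilde n(p_j)\prod_{\sigma_j=-}n(p_j)$.

For a set $\alpha$ of legs, $\delta_\alpha$ denotes restriction to the set where the positions of these legs agree. It is a contraction, and we regard the common position as a single leg. The letter $\st$ denotes an arbitrary product of translations of individual legs. An operator is \emph{of type $Q$ with weight $N$} if it is a sum $\sum_k\beta_kQ_k$ with $\sum_k|\beta_k|\le N$. Here each $Q_k$ has the form $Q$, for some choice of legs and translations, up to permutations of the legs and a choice of the signs of the legs involved. By Lemma \ref{cumulants} below, $c$ is bounded in $\ell^1$. Hence, on $\F_m$,
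\begin{equation}\label{types}
A,\ V,\ W\ \text{ are of types }\ \delta_{ijk}^*,\quad\delta_{ij}^*\delta_{ij}\st,\quad\delta_{ijk}\st,\quad\text{with weight }Cm^2 .
\end{equation}

Fix $m_0\in\{1,2\}$ and a finitely supported $f'\in\F_{m_0}$ with $\|f'\|\le1$. Define $u(t)=(u_m(t))_{m\ge1}$ by
\[
\langle u(t),\psi\rangle:=\rho\big((Jf')^*\,\Psi^tJ\psi\big).
\]
Put $m_\lambda:=(\log\log\lambda^{-1})^2$. For $m\le m_\lambda$, a factor $(Cm)^{Cm}$ grows more slowly than any power of $\lambda^{-1}$.

\begin{proposition}[The hierarchy]\label{hierarchy}
Every sequence $L\to\infty$ has a subsequence along which the cumulants and $u(t)$ converge pointwise, for all $t$. The limit has the following properties.
\begin{itemize}
\item[(i)] $\ii\partial_tu=\cK^*u$, where $\cK=\Omega+\lambda(A+V+W)+\lambda^2R$. The operator $R$ lowers the number of legs and vanishes on $\F_1\oplus\F_2$. On $\F_m$ it is of type $Y\delta_{ijk}\st$, where $\|Y\|\le1$, with weight $(Cm)^{Cm}$.
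\item[(ii)] $\|u_m(t)\|\le C_0^m$ for all $t\in\R$ and $m\le m_\lambda$.
\item[(iii)] $\|u_m(0)-\mathbf 1_{m=m_0}\sN f'\|\le C(m)\lambda$.
\end{itemize}
\end{proposition}

From now on $u$ denotes such a limit. The bound (ii) only shows that the term $\lambda A^*u_{m+2}$ in the equation for $u_m$ is $O(\lambda)$. Over a time $\lambda^{-2}$ this is too large by a factor $\lambda^{-1}$. The next result recovers this factor. In it, $\chi_m$ is the projection defined in \eqref{chi}, which removes a small set of momenta.

\begin{proposition}[The space-time bound]\label{spacetime}
For $m\ge3$, $\lambda\le\lambda_0(m)$ and every interval $I$ of length $\lambda^{-2}$,
\[
\|\chi_mA^*u_{m+2}\|_{L^2(I;\F_m)}\le C_1^m .
\]
\end{proposition}

This bound allows us to truncate the hierarchy at a number of legs independent of $\lambda$, and then to close it. On $\F_{m_0}$ define
\begin{equation}\label{D}
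D:=\int_0^\infty\dd r\;W\,U(r)\,A\,U(-r).
\end{equation}
Two triples among at most four legs share at least two legs. Hence the integrand has norm at most $C\jp r^{-6/5}$, by Lemma \ref{triples}(i).

\begin{proposition}[The kinetic approximation]\label{kinetic}
Let $f\in\F_{m_0}$ with $\|f\|\le1$. If $m_0=2$, assume that the two legs of $f$ have opposite signs and that $\hat f$ is supported in $|p_1+p_2|\le\lambda^{3/2}$. Then
\[
\langle u(t/\lambda^2),f\rangle-\big\langle\sN f',\ee^{t(\ii\lambda^{-2}\Omega-D)}f\big\rangle\longrightarrow0\qquad(\lambda\to0),
\]
uniformly in $f$, $f'$, $\tau$, $t\in[0,T]$ and the choice of the limit $u$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
It remains to compute $D$. By Lemma \ref{cumulants}, replacing $n_\lambda$ with $n$ changes $D$ by $O(\lambda)$. After this replacement, $W$ merges two legs of sign $\sigma$ and one of sign $-\sigma$ with the symbol $\sigma w$.

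Let $m_0=1$. There are two ways to contract the three legs created by $A$ with those annihilated by $W$. So $D$ acts on a leg of sign $+$ as multiplication by \eqref{Gamma}. This proves Theorem \ref{main2}.

Let $m_0=2$, and let the legs $+$ and $-$ have momenta $p$ and $K-p$. Then $D$ is a direct integral of operators $D(K)$ on $L^2(\dd p)$. The integrand of \eqref{D} is norm continuous in $K$, uniformly in $\tau$, and hence so is $D(K)$. We apply $D(0)$ to a function $G(p)$. The operator $A$ produces legs $+$ with momenta $p_1,p_2$ and legs $-$ with momenta $-p_3,-p_4$, where $p_1+p_2=p_3+p_4$. The coefficient of the product of the four creation operators is $G_4-G_1$. After symmetrization it is $\frac12(G_3+G_4-G_1-G_2)$. The part $\sigma=+$ of $W$ has four contractions. With $p=p_4$, it contributes
\[
2\int_0^\infty\dd r\int\dd p_1\,\dd p_2\;\ee^{\ii rE}\,w\,(G+G_3-G_1-G_2).
\]
After the exchange $(p_1,p_2)\leftrightarrow(p_4,p_3)$, the part $\sigma=-$ gives the same expression with $\ee^{-\ii rE}$. Therefore $D(0)=\cL$.

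Write $\zeta(G)=Jf$. Then $\hat f(p,K-p)=\lambda^d\sum_x\ee^{-\ii K\cdot x}G(\lambda^2x,p)$. By Poisson summation this equals $\lambda^{-d}\check G(K/\lambda^2,p)\mathbf 1_{|K|\le\lambda^{3/2}}$ up to $o(1)$ in $L^2$, where $\check G$ is the Fourier transform in $X$. The same applies to $G'$. For $K=\lambda^2k$ with $k$ fixed,
\[
\ii\lambda^{-2}\big(\omega(p)-\omega(K-p)\big)-D(K)\longrightarrow\ii k\cdot\nabla\omega-\cL
\]
in operator norm, and $\sN\to n\tilde n$. The semigroups are bounded by $\ee^{Ct}$. Theorem \ref{main1} follows by dominated convergence in $k$ and Plancherel's theorem.
\end{proof}

Propositions \ref{hierarchy}, \ref{spacetime} and \ref{kinetic} are proved in Sections \ref{sec:hierarchy}, \ref{sec:spacetime} and \ref{sec:kinetic}. Section \ref{sec:free} contains the dispersive estimates.

Several ingredients come from earlier work. Stationarity and the Cauchy--Schwarz inequality are used to control remainders in \cite{LS11,BGSS}, together with a subdivision of time, as is unitarity in \cite{EY}. Space-time bounds for collision terms were introduced for the Gross--Pitaevskii hierarchy in \cite{KM}, and were derived from Duhamel expansions in \cite{CP}. Our estimates for the free evolution follow Kato \cite{Ka} and Iorio and O'Carroll \cite{IO}. The new steps are the iteration over time scales in Section \ref{sec:spacetime} and the closure argument in Section \ref{sec:kinetic}.

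\section{The hierarchy: proof of Proposition \ref{hierarchy}}\label{sec:hierarchy}

The following consequence of the cluster expansion is proved in Appendix \ref{app}. Let $c^0$ denote the function $c$ for $\lambda=0$, whose Fourier transform is $n$.

\begin{lemma}\label{cumulants}
For small $\lambda$, uniformly in $L$ and $\tau\in[\tau_0,\infty]$,
\[
\sum_x|c(x)-c^0(x)|\le C\lambda,\qquad\sum_x\jp x|c(x)|\le C,\qquad
\sum_{\xi_2,\dots,\xi_m}|c_m(\xi_1,\dots,\xi_m)|\le\lambda(Cm)^m\quad(m\ge4).
\]
\end{lemma}

\subsection{Norms of Wick polynomials}
Put $f^\dagger_\xi:=\overline{f_{\bar\xi}}$ and $\mathcal E(f):=\ee^{z(f)-\Phi(f)}$. The commutation relations give
\[
\rho\big((\Op\mathcal E(f))^*\Op\mathcal E(g)\big)=\exp\Big(\nu\sum_x\overline{f_{(x,+)}}\,g_{(x,+)}+\Phi(f^\dagger+g)-\Phi(f^\dagger)-\Phi(g)\Big).
\]
Let $\psi\in\F_m$ and $\psi'\in\F_{m'}$, with $m'\le m$. By this formula, $\rho((J\psi')^*J\psi)$ is a sum over partitions of the $m+m'$ legs in which every block contains legs of both $\psi$ and $\psi'$. By the Schur test, such a block defines an operator whose norm is at most the corresponding sum in Lemma \ref{cumulants}, plus $\nu$ in the case of a pair. The partitions into pairs give $\sN$, with $n_\lambda$ in place of $n$. Every other partition carries a factor $\lambda$, and there are at most $(2m)^{2m}$ partitions. Thus
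\begin{equation}\label{gram}
\big|\rho\big((J\psi')^*J\psi\big)-\langle\psi',\sN\psi\rangle\big|\le\lambda(Cm)^{Cm}\|\psi\|\|\psi'\| .
\end{equation}
This gives (iii). By the Cauchy--Schwarz inequality and stationarity,
\[
|\langle u(t),\psi\rangle|^2\le\rho\big((Jf')^*Jf'\big)\,\rho\big((J\psi)^*J\psi\big)\le\big(C^m+\lambda(Cm)^{Cm}\big)\|\psi\|^2,
\]
which gives (ii). Both bounds pass to pointwise limits.

\subsection{The generator}
Commuting with \eqref{H}, we find $\partial_t\Psi^t\Op P=\ii\Psi^t\Op\mathsf LP$, where
\[
\mathsf L=\sum_\xi\sigma\Big(\big((hz)_\xi+\lambda z_\xi^2z_{\bar\xi}\big)\frac{\partial}{\partial z_\xi}+\frac{\lambda\nu}2z_\xi^2\frac{\partial^2}{\partial z_\xi^2}\Big).
\]
On $\mathcal E(f)$, the derivative $\partial/\partial z_\xi$ acts as $f_\xi$. Multiplication by $z_\xi$ acts as $\ee^{-\Phi}\partial_\xi\ee^\Phi$, where $\partial_\xi:=\partial/\partial f_\xi$. Denoting derivatives of $\Phi$ by subscripts, we obtain
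\begin{multline*}
\mathsf L\mathcal E=q(f)\mathcal E+\sum_\xi\sigma(hf)_\xi\partial_\xi\mathcal E+\frac{\lambda\nu}2\sum_\xi\sigma f_\xi^2\big(\partial_\xi^2+2\Phi_\xi\partial_\xi\big)\mathcal E\\
+\lambda\sum_\xi\sigma f_\xi\Big(\partial_\xi^2\partial_{\bar\xi}+\Phi_{\bar\xi}\partial_\xi^2+2\Phi_\xi\partial_\xi\partial_{\bar\xi}+(\Phi_{\xi\xi}+\Phi_\xi^2)\partial_{\bar\xi}+2(\Phi_{\xi\bar\xi}+\Phi_\xi\Phi_{\bar\xi})\partial_\xi\Big)\mathcal E,
\end{multline*}
where $q(f)$ collects the terms in which no derivative falls on $\mathcal E$. We have $\E\mathcal E(f)=1$ for all $f$, and $\E\mathsf L\mathcal E=0$ by stationarity. Applying $\E$ therefore shows that $q=0$.

By \eqref{J}, it follows that $\partial_t\Psi^tJ\psi=\Psi^tJ(\ii\cK\psi)$. Here $\cK$ is obtained from the last display by replacing $f_\xi$ with $\sa_\xi$ and $\partial_\xi$ with $\sa_\xi^*$, in normal order. The quadratic part of $\Phi$ contributes $\tilde\sa_{\bar\xi}$ to $\Phi_\xi$, the constant $\varrho$ to $\Phi_{\xi\bar\xi}$, and nothing to $\Phi_{\xi\xi}$. This yields $\Omega+\lambda(A+V+W)$.

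Each remaining term contains a cumulant of order at least four. It annihilates at least three legs and creates at most two. For fixed relative positions in the cumulants, it restricts the annihilated legs, after translations, to a common site. So it factors through some $\delta_{ijk}\st$. Summing over the relative positions with Lemma \ref{cumulants} gives the description of $\lambda^2R$ in (i).

Finally, every term of $\cK-\Omega$ contains an undressed factor $\sa_\xi$ or $\sa_{\bar\xi}$. If $\psi$ is finitely supported, then so is $\cK\psi$, and it involves only finitely many values of the cumulants. Hence the functions $\langle u(t),\psi\rangle$ are bounded and Lipschitz, uniformly in $L$. A diagonal argument gives the subsequence, and the integrated equation passes to the limit. All operators are bounded between sectors with a fixed number of legs, so the equation holds strongly in each $\F_m$. \qed

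\section{Estimates for the free evolution}\label{sec:free}

In this section functions need not be symmetric in the legs. The signs of the legs are fixed but arbitrary. Reversing them replaces $U(t)$ with $U(-t)$, so all results hold in both directions of time. We write $U_\alpha$ for the evolution of the legs in $\alpha$ alone.

\subsection{Smoothing}
Up to a phase, one leg evolves by convolution with $g_{\pm t}$, where $\hat g_t=\ee^{\ii t\omega}$. We have $\|g_t\|_2=1$ and $\|g_t\|_1\le\ee^{C|t|}$. For a pair with total momentum $K$, the modulus of $\int\dd q\,\ee^{\ii t(\omega(q)\pm\omega(K-q))}$ equals
\[
\prod_{i=1}^d\big|J_0\big(4t\cos(K^i/2)\big)\big|\qquad\text{or}\qquad\prod_{i=1}^d\big|J_0\big(4t\sin(K^i/2)\big)\big|,
\]
where $J_0$ is the Bessel function. Both expressions are bounded by $Ck_t(K)$, where
\[
k_t(K):=\prod_{i=1}^3\jp{t\sin K^i}^{-1/2}.
\]
By Plancherel's theorem, $\|g_t\|_4^4\le C\int k_t^2\le C\jp t^{-3}\log^3(2+|t|)$. Van der Corput's lemma gives $\|g_t\|_\infty\le C\jp t^{-d/3}$. In particular,
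\begin{equation}\label{decay}
\|g_t\|_4^2\le C\jp t^{-6/5},\qquad\|g_t\|_\infty\le C\jp t^{-1}.
\end{equation}
Define $b(K)^2:=\int_0^\infty\dd t\,k_t(K)$. Then $b\ge1$. Since $\|k_t\|_{L^{11/4}}\le C\jp t^{-12/11}$, Minkowski's inequality gives
\begin{equation}\label{bLp}
b^2\in L^{11/4}(\T^d).
\end{equation}
Put $B_{ij}:=b(K)^{-1}\delta_{ij}$, where $K=p_i+p_j$ is the momentum of the merged leg $(ij)$. In Fourier variables, $\delta_{ij}$ integrates over $p_i$ at fixed $K$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{factor}
\delta_{ijk}=Z\,B_{ij},\qquad Z:=\delta_{(ij)k}\,b(K),\qquad\|Z\|\le\|b\|_{L^2}\le C .
\end{equation}

We call an operator $X$ \emph{smooth} if $\|X\|\le C$ and $\int_\R\dd t\,\|XU(t)\psi\|^2\le C\|\psi\|^2$. This property is preserved if $X$ is multiplied on the left by a contraction, or on the right by a contraction that commutes with $U$. For $I=[0,\ell]$ and $t\in I$ put $\cI F(t):=\int_0^t\dd s\,U(t-s)F(s)$.

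\begin{lemma}\label{smooth}
The operators $B_{ij}$ and $\delta_{ijk}$ are smooth. For smooth $X,X'$,
\begin{align}
\sup_{t\in I}\|\cI X^*F(t)\|&\le C\|F\|_{L^2(I)},\label{dual}\\
\|X\cI F\|_{L^2(I)}&\le C\|F\|_{L^1(I)},\label{L1}\\
\|X\cI X'^*F\|_{L^2(I)}&\le C\log(2+\ell)\,\|F\|_{L^2(I)}.\label{log}
\end{align}
The same holds if some of the legs on which $X,X'$ do not act are left unevolved.
\end{lemma}

\begin{proof}
At fixed $K$, the norm of $B_{ij}U(t)B_{ij}^*$ is at most $Cb(K)^{-2}k_t(K)$. Its integral over $t$ is bounded uniformly in $K$. So $B_{ij}$ is smooth by the $TT^*$ argument and Young's inequality, and $\delta_{ijk}$ is smooth by \eqref{factor}. The bound \eqref{dual} is dual to smoothness, and \eqref{L1} follows from Minkowski's inequality.

For \eqref{log}, decompose $\{0<s<t<\ell\}$ into $O(\log(2+\ell))$ generations of dyadic squares and a family of diagonal triangles of side at most one. Within each generation, the projections of the squares on either axis are disjoint. On a square, use \eqref{dual} and the smoothness of $X$. On the triangles, use the boundedness of $X$ and $X'$.
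\end{proof}

\subsection{Encounters of legs}
The logarithm in \eqref{log} has to be removed when both operators act on three legs. We also need to know when such terms are small. The following seminorm measures whether two legs meet, now or in the future:
\[
\out\psi:=\max_{i\ne j}\,\sup_\st\bigg(\sup_{r\ge0}\|\delta_{ij}\st U(r)\psi\|+\Big(\int_0^\infty\dd r\,\|B_{ij}\st U(r)\psi\|^2\Big)^{1/2}\bigg).
\]
It is invariant under translations and permutations of the legs. It satisfies $\out\psi\le C\|\psi\|$, and $\out{U(r)\psi}\le\out\psi$ for $r\ge0$.

\begin{lemma}\label{triples}
Let $\alpha,\beta$ be triples of legs and $Q(t):=\delta_\alpha\st U(t)\delta_\beta^*$.
\begin{itemize}
\item[(i)] If $|\alpha\cap\beta|\ge2$ then $\|Q(t)\|\le C\jp t^{-6/5}$. If $|\alpha\cap\beta|=2$ then also $\|Q(t)\psi\|\le\ee^{C|t|}\out\psi$.
\item[(ii)] If $|\alpha\cap\beta|\le1$ then $\|\delta_\alpha\st\,\cI\,\delta_\beta^*F\|_{L^2(I)}^2\le C\int_I\dd s\,\out{F(s)}^2$.
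\end{itemize}
In particular, $\|\delta_\alpha\st\,\cI\,\delta_\beta^*F\|_{L^2(I)}\le C\|F\|_{L^2(I)}$ in all cases.
\end{lemma}

\begin{proof}
(i) If $\alpha=\beta$ then $Q(t)$ acts on the merged leg by convolution with a product of three translates of $g_{\pm t}$. The $\ell^1$ norm of this product is at most $\|g_t\|_2\|g_t\|_4^2$.

Now let $\alpha=\{1,2,3\}$ and $\beta=\{1,2,4\}$. Move the evolution and the translation of leg $3$ to the right, and those of leg $4$ to the left. What remains sends $\psi(y,x_3)$, where $y$ is the position of the leg being split, to
\[
g_{\pm t}(x-y+y_1)\,g_{\pm t}(x-y+y_2)\,\psi(y,x).
\]
Here $x$ is the position of the merged leg, $y$ becomes the position of leg $4$, and $y_1,y_2$ are fixed. The norm of this map is at most $\|g_t\|_\infty^2$. For the second bound, decompose according to $x-y$. The resulting coefficients have $\ell^1$ norm at most $\|g_t\|_2^2=1$, and $U_3(t)$ is a sum of translations with weight $\|g_t\|_1$.

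(ii) Choose pairs $\{i,j\}\subset\alpha\setminus\beta$ and $\{k,l\}\subset\beta\setminus\alpha$. By \eqref{factor}, $\delta_\alpha=ZB_{ij}$ and $\delta_\beta^*=B_{kl}^*Z'^*$. The operator $B_{ij}$, and the evolution and translations of the legs $i,j$, commute with $B_{kl}^*Z'^*$. We fix $t$ and apply \eqref{dual} to $B_{kl}$ and the evolution of the legs other than $i,j$. This gives
\[
\|\delta_\alpha\st\,\cI\,\delta_\beta^*F(t)\|^2\le C\int_0^t\dd s\,\|B_{ij}\st U(t-s)F(s)\|^2 .
\]
Integrating over $t$ proves (ii).
\end{proof}

The next lemma shows that splitting, accumulated over a kinetic time, creates few encounters.

\begin{lemma}\label{outgoing}
Let $\beta$ be a triple and $0\le t\le T\lambda^{-2}$. Then
\[
\out{\lambda\,\cI\,\delta_\beta^*F(t)}\le C(T)\,\sup_{0\le s\le t}\Big(\lambda^{1/5}\|F(s)\|+\out{F(s)}\Big).
\]
The last term is absent if $F$ has at most two legs.
\end{lemma}

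\begin{proof}
We may assume $\sup_s\|F(s)\|=1$. Put $Y:=\lambda\cI\delta_\beta^*F(t)$ and fix a pair $\{i,j\}$.

Suppose first that $i,j\notin\beta$, which is possible only if $F$ has at least three legs. We apply \eqref{dual} to $\delta_\beta$ and the legs other than $i,j$, and get
\[
\|\delta_{ij}\st U(r)Y\|^2\le C\lambda^2\int_0^t\dd s\,\|\delta_{ij}\st U(r+t-s)F(s)\|^2 .
\]
The same holds with $B_{ij}$. Such pairs therefore contribute at most $C(T)\sup_s\out{F(s)}$.

Suppose next that $i,j\in\beta$. The position of the third leg of $\beta$ records the point of splitting, so that $\|\delta_{ij}\st U(s)\delta_\beta^*\|\le\|g_s\|_4^2$. Hence
\begin{equation}\label{case2}
\|\delta_{ij}\st U(r)Y\|\le C\lambda\int_0^t\dd s\,\jp{r+s}^{-6/5}.
\end{equation}

Finally, let $\beta=\{i,k,l\}$ and $j\notin\beta$. Write $\delta_\beta^*=B_{kl}^*Z^*$. As a function of $K=p_k+p_l$, the vector $Z^*\psi$ equals $b(K)\ee^{-\ii K\cdot x_i}\psi$. For $\|\psi\|\le1$ we therefore have
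\[
\|\delta_{ij}\st U_{ij}(s)Z^*\psi\|^2=\int\dd K\,b(K)^2\eta(K),\qquad\eta(K):=\|\delta_{ij}\st U_{ij}(s)\ee^{-\ii K\cdot x_i}\psi\|^2\le1 .
\]
By Plancherel's theorem in $K$,
\[
\int\dd K\,\eta(K)=\sum_{x,y}|g_s(x-y+y_1)|^2\,\|\psi'(y,x)\|^2\le\|g_s\|_\infty^2\le C\jp s^{-2}.
\]
Here $\psi'$ is $\psi$ with leg $j$ evolved and translated, and the norm is taken in the remaining legs. H\"older's inequality and \eqref{bLp} give $\int b^2\eta\le\|b^2\|_{L^{5/2}}(\int\eta)^{3/5}\le C\jp s^{-6/5}$. Applying \eqref{dual} to $B_{kl}$ and the legs other than $i,j$, we conclude that
\begin{equation}\label{case3}
\|\delta_{ij}\st U(r)Y\|\le C\lambda\Big(\int_0^t\dd s\,\jp{r+s}^{-6/5}\Big)^{1/2}.
\end{equation}
The right-hand sides of \eqref{case2} and \eqref{case3} are at most $C\lambda$. Their norms in $L^2(\dd r)$ are at most $C\lambda\jp t^{3/10}$ and $C\lambda\jp t^{2/5}$. Since $b\ge1$, the claim follows.
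\end{proof}

\subsection{The momentum cutoff}
A pair disperses slowly when $b(K)$ is large, and $\lambda V$ is then not a small perturbation. We remove such pairs. Let $\cZ:=\{K:b(K)^2>\lambda^{-4/5}\}$. By \eqref{bLp}, $|\cZ|\le C\lambda^{11/5}$. Define
\begin{equation}\label{chi}
\chi_1=\chi_2:=1,\qquad\chi_m:=\prod_{i<j}\mathbf 1(p_i+p_j\notin\cZ)\quad(m\ge3).
\end{equation}

\begin{lemma}\label{cutoff}
We have $\|(1-\chi_{m+2})A\chi_m\|+\|(1-\chi_m)V\chi_m\|\le Cm^4\lambda^{11/10}$. For $m\ge3$, the operator $\chi_mV\chi_m$ is of type $\chi_mB_{ij}^*YB_{ij}\st\chi_m$, where $\|Y\|\le1$, with weight $Cm^2\lambda^{-4/5}$.
\end{lemma}

\begin{proof}
Bound $1-\chi$ by the sum over pairs of $\mathbf 1(p_k+p_l\in\cZ)$, and use \eqref{types}. If the pair is untouched, or is the scattered pair, then $p_k+p_l$ is conserved, and the term vanishes because of the factor $\chi_m$. In every other case, the adjoint of the term involves $\delta_\alpha\mathbf 1(p_k+p_l\in\cZ)$, and $p_k+p_l$ is uniformly distributed under the integration that defines $\delta_\alpha$. By the Cauchy--Schwarz inequality, this operator has norm at most $|\cZ|^{1/2}$. The second claim follows from $\delta_{ij}^*\delta_{ij}=B_{ij}^*b(K)^2B_{ij}$.
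\end{proof}

\section{The space-time bound: proof of Proposition \ref{spacetime}}\label{sec:spacetime}

For $0<\epsilon\le1$ define
\[
S_m(\epsilon):=\sup_I\|\chi_mA^*u_{m+2}\|_{L^2(I)},\qquad P_m(\epsilon):=\sup_I\|B_{12}\chi_mu_m\|_{L^2(I)},
\]
where $I$ ranges over the intervals of length $\epsilon^2\lambda^{-2}$. These quantities are finite for $m+2\le m_\lambda$.

\subsection{A recursive inequality}

\begin{lemma}\label{recursion}
For $3\le m\le m_\lambda-2$ and $0<\epsilon\le1$,
\begin{align}
P_m(\epsilon)&\le Cm^4\log\lambda^{-1}\,\big(C_0^m+\epsilon S_m(\epsilon)\big),\label{Pm}\\
S_{m-2}(\epsilon)&\le Cm^{8}\,\big(C_0^m+\epsilon S_m(\epsilon)\big).\label{Sm}
\end{align}
\end{lemma}

\begin{proof}
The function $v:=\chi_mu_m$ solves
\[
(\ii\partial_t-\Omega)v=\lambda\chi_m\Big(A^*u_{m+2}+V^*v+V^*(1-\chi_m)u_m+\lambda(R^*u)_m+W^*u_{m-2}\Big).
\]
We apply Duhamel's formula from the left end of $I$, and estimate $\|Xv\|_{L^2(I)}$ for a smooth operator $X$. Proposition \ref{hierarchy}(ii) holds at all times, so the initial value contributes at most $CC_0^m$. The five source terms contribute at most
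\begin{align*}
&C\epsilon S_m(\epsilon)&&\text{by \eqref{L1} and the Cauchy--Schwarz inequality},\\
&Cm^2\lambda^{1/5}\log\lambda^{-1}\,P_m(\epsilon)&&\text{by \eqref{log} and Lemma \ref{cutoff}},\\
&Cm^4\lambda^{1/10}C_0^m&&\text{by \eqref{L1} and Lemma \ref{cutoff}},\\
&(Cm)^{Cm}\lambda\log\lambda^{-1}\,C_0^m&&\text{by \eqref{log} and Proposition \ref{hierarchy}(i)},\\
&Cm^2\log\lambda^{-1}\,C_0^m&&\text{by \eqref{log} and \eqref{types}}.
\end{align*}
Take $X=B_{12}$. Since $m\le m_\lambda$, the second term can be absorbed into the left-hand side. This proves \eqref{Pm}.

Next take $X=m^{-2}\chi_{m-2}A^*$. By Lemma \ref{cutoff}, $\|X(1-\chi_m)\|\le Cm^2\lambda^{11/10}$. So replacing $Xu_m$ with $Xv$ costs at most $Cm^2\lambda^{1/10}C_0^m$ in $L^2(I)$. The second source term is bounded by means of \eqref{Pm}, the logarithms being compensated by $\lambda^{1/5}$. In the fifth source term we write $X\chi_m=X-X(1-\chi_m)$. By Lemma \ref{triples}, the first part contributes at most $Cm^2C_0^m$, with no logarithm. By \eqref{dual}, the second contributes at most $Cm^4\lambda^{1/10}C_0^m$. This proves \eqref{Sm}.
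\end{proof}

\subsection{Iteration over time scales}
Iterating \eqref{Sm} at fixed $\epsilon$ produces a divergent series. We therefore shorten the interval as the number of legs grows. Subdividing $I$ gives $S_m(\epsilon)\le2\epsilon^{-1}S_m(\epsilon^2)$, while two applications of \eqref{Sm} gain a factor $\epsilon^2$. Hence
\begin{equation}\label{iterate}
S_m(\epsilon)\le Cm^{16}\big(C_0^m+\epsilon\,S_{m+4}(\epsilon^2)\big),\qquad m+6\le m_\lambda .
\end{equation}
We use \eqref{iterate} successively for $S_{m+4i}(\epsilon_i)$, where $\epsilon_i:=2^{-2^i}$, and stop at the first $i$ with $\epsilon_i\le\lambda$. At that point the interval has length at most one, so that $S_{m+4i}(\epsilon_i)\le C(m+4i)^2C_0^{m+4i}$ by Proposition \ref{hierarchy}(ii). The number of steps is $O(\log\log\lambda^{-1})$. For $\lambda\le\lambda_0(m)$, the number of legs thus stays below $m_\lambda$.

We have $\epsilon_0\cdots\epsilon_{i-1}=2^{1-2^i}$. Using $x^k\le k!\,\ee^x$, we find
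\[
S_m(\tfrac12)\le\sum_{i\ge0}2^{1-2^i}\big(C(m+4i)^{16}\big)^{i+1}C_0^{m+4i}\le(\ee C_0)^m\sum_{i\ge0}2^{1-2^i}C^{i+1}(16i+16)!\,.
\]
The last series converges. Since $S_m(1)\le2S_m(\frac12)$, Proposition \ref{spacetime} follows. \qed

\medskip
By \eqref{Pm}, we have also shown that
\begin{equation}\label{Pfinal}
P_m(1)\le C(m)\log\lambda^{-1}\qquad(m\ge3).
\end{equation}

\section{The kinetic approximation: proof of Proposition \ref{kinetic}}\label{sec:kinetic}

It suffices to argue along an arbitrary sequence $\lambda\to0$, on which $f,f',\tau,t$ and $u$ may depend. We construct an approximate solution of $\partial_s\psi=\ii\cK\psi$ on $I:=[0,T\lambda^{-2}]$ and pair it with $u$.

\subsection{The approximate solution}
In this section $m$ ranges over $m_0,m_0+2,\dots$. Let $X\in\{W,A^*\}$. By \eqref{types}, the operator $XU(r)A$ on $\F_m$ is a sum of the operators $Q(r)$ of Lemma \ref{triples}. For $m=m_0$, let $\Sigma_m^X(r)$ be the whole sum. For $m>m_0$, let it be the part with $\alpha=\beta$. This part is the fully contracted term in Wick's theorem, and hence it is the second quantization of a one-leg Fourier multiplier. In both cases,
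\begin{equation}\label{Sigma}
\|\Sigma_m^X(r)\|\le Cm\jp r^{-6/5}.
\end{equation}
The linear dependence on $m$ is essential below. Put $D_m^X:=\int_0^\infty\dd r\,\Sigma_m^X(r)U(-r)$. Given $r_0\ge1$, define
\[
D_{m_0}:=D^W_{m_0}=D,\qquad D_m:=\int_0^{r_0}\dd r\;\Sigma^W_m(r)U(-r)\quad(m>m_0).
\]
Then $\|D_m\|\le Cm$ and $\|D_m-D_m^W\|\le Cmr_0^{-1/5}$. For $m>m_0$, the operator $D_m$ is a sum of translations with weight $C(m,r_0)$. In particular, it commutes with $\chi_m$, and $\out{D_m\psi}\le C(m,r_0)\out\psi$.

We divide $I$ into consecutive intervals $I_1,I_2,\dots$ of length $t_0\lambda^{-2}$, the last one possibly shorter. The constant $t_0\in(0,1]$ is fixed in Lemma \ref{tail}. Choose integers $m_0<M_1<M_2<\cdots$ of the parity of $m_0$, and put $\theta_m(s):=\mathbf 1(m<M_j)$ for $s\in I_j$. Define $\psi=(\psi_m)$ by the triangular system
\begin{equation}\label{system}
\partial_s\psi_m=\ii\Omega\psi_m-\lambda^2\theta_mD_m\psi_m+\ii\lambda\theta_{m-2}\,\chi_mA\psi_{m-2},\qquad\psi(0)=f,
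\end{equation}
where $\psi_{m_0-2}:=0$. Then $\psi_m=\chi_m\psi_m$, and $\psi_m=0$ on $I_j$ for $m>M_j$. Moreover,
\begin{equation}\label{lowest}
\psi_{m_0}(s)=\ee^{s(\ii\Omega-\lambda^2D)}f .
\end{equation}
In the next two lemmas, $r_0$ and the $M_j$ are fixed. The constants implicit in $\lesssim$ may depend on them and on $T$.

\begin{lemma}\label{bounds}
We have $\sup_I\|\psi_m\|\le C(m,T)$. For $m>m_0$,
\[
\sup_I\,\out{\psi_m}\lesssim\lambda^{1/10},\qquad\|B_{ij}\st\psi_m\|_{L^2(I)}\lesssim\log\lambda^{-1}.
\]
\end{lemma}

\begin{proof}
The first bound follows by induction on $m$ from Duhamel's formula, \eqref{dual} and Gronwall's inequality. The last bound then follows from \eqref{L1} and \eqref{log}. For $m>m_0$ write
\begin{equation}\label{duhamel}
\psi_m=\ii\lambda\,\cI\big(\theta_{m-2}A\psi_{m-2}\big)+\cI e_m,\qquad e_m:=-\lambda^2\theta_mD_m\psi_m-\ii\lambda\theta_{m-2}(1-\chi_m)A\psi_{m-2}.
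\end{equation}
By Lemma \ref{cutoff},
\begin{equation}\label{em}
\out{e_m}\lesssim\lambda^2\big(\out{\psi_m}+\lambda^{1/10}\big).
\end{equation}
Lemma \ref{outgoing} now gives
\[
\out{\psi_m(s)}\lesssim\lambda^{1/10}+\mathbf 1_{m-2>m_0}\sup_I\,\out{\psi_{m-2}}+\lambda^2\int_0^s\dd s'\,\out{\psi_m(s')} .
\]
We conclude by Gronwall's inequality and induction on $m$.
\end{proof}

\begin{lemma}\label{closure}
For $X\in\{W,A^*\}$ and $m\ge m_0$, we have $\|X\psi_{m+2}-\ii\lambda\theta_mD_m^X\psi_m\|_{L^2(I)}\to0$.
\end{lemma}

\begin{proof}
Apply $X$ to \eqref{duhamel}, with $m+2$ in place of $m$. By \eqref{factor}, Minkowski's inequality, \eqref{em} and Lemma \ref{bounds},
\[
\|X\cI e_{m+2}\|_{L^2(I)}\lesssim\int_I\dd s\,\out{e_{m+2}(s)}\lesssim\lambda^{1/10}.
\]
The other term is $\ii\lambda\int_0^s\dd r\,XU(r)A\,(\theta_m\psi_m)(s-r)$. We claim that $XU(r)A$ may be replaced with $\Sigma_m^X(r)$. For $m=m_0$ they are equal. For $m>m_0$ we use Lemmas \ref{triples} and \ref{bounds}. The terms with $|\alpha\cap\beta|\le1$ are $\lesssim\lambda^{1/10}$ in $L^2(I)$. Those with $|\alpha\cap\beta|=2$ are
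\[
\lesssim\int_0^\infty\dd r\,\min\big(\jp r^{-6/5},\ee^{Cr}\lambda^{1/10}\big)\longrightarrow0 .
\]
This proves the claim.

By \eqref{system}, $\|\psi_m(s-r)-U(-r)\psi_m(s)\|\lesssim\lambda r$ for $0\le r\le s$. The function $\theta_m$, extended by zero to negative times, has at most two jumps. Therefore
\[
\lambda\big\|(\theta_m\psi_m)(\cdot-r)-U(-r)\theta_m\psi_m\big\|_{L^2(I)}\lesssim\min\big(1,\lambda\jp r\big).
\]
The lemma follows from \eqref{Sigma} and dominated convergence in $r$.
\end{proof}

\subsection{Choice of the truncation}

\begin{lemma}\label{tail}
There is a constant $t_0\in(0,1]$ with the following property. For every $\varepsilon>0$ one can choose the $M_j$ so that, for every $r_0$,
\[
\limsup_{\lambda\to0}\sum_jC_1^{M_j}\,\lambda\,\|\psi_{M_j}\|_{L^2(I_j)}\le\varepsilon .
\]
\end{lemma}

\begin{proof}
By \eqref{system} and $\chi_m\psi_m=\psi_m$,
\[
\partial_s\|\psi_m\|^2\le Cm\lambda^2\|\psi_m\|^2+2\lambda\,|\langle A^*\psi_m,\psi_{m-2}\rangle| .
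\]
Put $y_m(t):=\limsup_{\lambda\to0}\|\psi_m(t\lambda^{-2})\|^2$ and $t_{j}:=(j-1)t_0$ for $j\ge1$. We use Lemma \ref{closure} with $X=A^*$, the bound \eqref{Sigma} and Fatou's lemma. For $t\in\lambda^2I_j$, this gives
\[
y_m(t)\le y_m(t_j)+C_2m\int_{t_j}^t(y_m+y_{m-2})\quad(m\le M_j),\qquad y_m(t)=0\quad(m>M_j).
\]
The constant $C_2$ does not depend on $r_0$ or on the $M_j$. By induction on $j$ and $m$, we have $y_m\le\bar y_m$, where $\bar y$ solves the same system with equality and with $\bar y_m(0)=\mathbf 1_{m=m_0}$.

We may assume $C_1\ge1$. Define $a_0$ by $\ee^{a_0/4}=2C_1$, and put
\[
C_3:=C_2(1+3\ee^{2a_0}),\qquad t_0:=\min\big(1,a_0/(2C_3)\big).
\]
On $\lambda^2I_j$ let $a(t):=a_0-C_3(t-t_j)$, which lies in $[a_0/2,a_0]$. Then
\[
\frac{\dd}{\dd t}\sum_m\ee^{am}\bar y_m\le\sum_m\ee^{am}\bar y_m\big(-C_3m+C_2m+C_2(m+2)\ee^{2a_0}\big)\le0 .
\]
Hence $\bar y_{M_j}\le N_j(2C_1)^{-2M_j}$ on $\lambda^2I_j$, where $N_j:=\sum_m\ee^{a_0m}\bar y_m(t_j)$. The number $N_j$ is finite and depends only on $M_1,\dots,M_{j-1}$. The $j$-th term in the claim is thus at most $2^{-M_j}N_j^{1/2}$ in the limit. We choose the $M_j$ successively so that this is at most $2^{-j}\varepsilon$.
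\end{proof}

\subsection{Proof of Proposition \ref{kinetic}}
Fix $\varepsilon>0$ and choose the $M_j$ as in Lemma \ref{tail}. By Proposition \ref{hierarchy}(i),
\begin{equation}\label{pairing}
\langle u(0),\psi(t\lambda^{-2})\rangle-\langle u(t\lambda^{-2}),f\rangle=\int_0^{t\lambda^{-2}}\dd s\,\big\langle u(t\lambda^{-2}-s),(\partial_s-\ii\cK)\psi(s)\big\rangle .
\end{equation}
Only a fixed finite number of components of $u$ occur, and they are bounded. By \eqref{system}, $(\ii\cK-\partial_s)\psi$ is a sum of terms of the following five kinds.

\emph{(a) The term $\ii\lambda A\psi_{M_j}$ on $I_j$.} We have $\langle u,A\psi_{M_j}\rangle=\langle\chi_{M_j}A^*u_{M_j+2},\psi_{M_j}\rangle$. By Proposition \ref{spacetime} and Lemma \ref{tail}, these terms together contribute at most $\varepsilon+o(1)$.

\emph{(b) The terms $\ii\lambda\theta_m(1-\chi_{m+2})A\psi_m$.} By Lemma \ref{cutoff}, they are $\lesssim\lambda^{1/10}$ in $L^1(I)$.

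\emph{(c) The terms $\ii\lambda W\psi_{m+2}+\lambda^2\theta_mD_m\psi_m$.} By Lemma \ref{closure} and the Cauchy--Schwarz inequality, such a term equals $\lambda^2\theta_m(D_m-D_m^W)\psi_m$ up to $o(1)$ in $L^1(I)$. It contributes at most $C(m,T)r_0^{-1/5}+o(1)$.

\emph{(d) The terms $\ii\lambda V\psi_m$.} For $m\ge3$, Lemma \ref{cutoff} bounds the contribution by a constant times
\[
\lambda^{1/10}+\lambda^{1/5}\,P_m(1)\,\sup_\st\|B_{12}\st\psi_m\|_{L^2(I)}.
\]
This tends to zero by \eqref{Pfinal} and Lemma \ref{bounds}. For $m=1$ we have $V=0$. For $m=2$, the evolution \eqref{lowest} preserves the assumptions on $f$. On legs $+$ and $-$ with momenta $p_1$ and $p_2$, \eqref{AVW} gives
\[
V=2\,\delta_{12}^*\delta_{12}\big(n_\lambda(p_2)-n_\lambda(p_1)\big).
\]
The function $n_\lambda$ is even, and it is Lipschitz by Lemma \ref{cumulants}. Since $|p_1+p_2|\le\lambda^{3/2}$, the contribution is $\lesssim\lambda^{1/2}$.

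\emph{(e) The terms $\ii\lambda^2R\psi_m$.} They vanish for $m=m_0$. For $m>m_0$, Proposition \ref{hierarchy}(i) and Lemma \ref{bounds} give $\|R\psi_m\|\lesssim\out{\psi_m}\lesssim\lambda^{1/10}$. So they are $\lesssim\lambda^{1/10}$ in $L^1(I)$.

By Proposition \ref{hierarchy}(iii) and \eqref{lowest}, the first term of \eqref{pairing} equals $\langle\sN f',\ee^{t(\ii\lambda^{-2}\Omega-D)}f\rangle+o(1)$. The main term here depends neither on $r_0$ nor on the $M_j$. We let $\lambda\to0$, then $r_0\to\infty$, and then $\varepsilon\to0$. This proves Proposition \ref{kinetic}. \qed

\appendix
\section{Cumulants of the Gibbs state: proof of Lemma \ref{cumulants}}\label{app}

This is a standard application of the cluster expansion; compare \cite{Gi,FKSS2}. We give the argument because we need the dependence on $m$ and $\tau$. At fixed $L$ and $\lambda$, the moments for $\tau=\infty$ are the limits of those for finite $\tau$ (see \cite{Kn,FKSS2}). We may therefore assume $0<\nu\le\tau_0^{-1}$.

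Let $\mathbb W^T_{x,y}$ be the measure, of mass $\ee^{T\Delta}(x,y)$, on the paths $\gamma$ from $x$ to $y$ of duration $T=T(\gamma)$ of the random walk with generator $\Delta$. Put
\[
\mu_{x,y}:=\nu\sum_{T\in\{\nu,2\nu,\dots\}}\ee^{-\kappa T}\,\mathbb W^T_{x,y},\qquad\mu_\circ:=\sum_x\frac{\mu_{x,x}}{T},\qquad\mu_f:=\sum_{x,y}f_{(x,+)}f_{(y,-)}\,\mu_{x,y}.
\]
Two paths interact through
\[
v(\gamma,\gamma'):=\lambda\nu\sum_{r,r'}\int_0^\nu\dd t\;\mathbf 1\big(\gamma(r+t)=\gamma'(r'+t)\big),
\]
where $r$ and $r'$ run over the multiples of $\nu$ in $[0,T(\gamma))$ and $[0,T(\gamma'))$. The self-interaction $v(\gamma)$ is the same sum with $\gamma'=\gamma$ and $r<r'$. It satisfies $0\le v(\gamma)\le\lambda T(\gamma)^2$. Ginibre's representation \cite{Gi} states that, order by order in $f$,
\[
\E\,\ee^{z(f)}=\frac{\Xi(\mu_\circ+\mu_f)}{\Xi(\mu_\circ)},\qquad
\Xi(\mu):=\sum_{N\ge0}\frac1{N!}\int\mu^{\otimes N}(\dd\gamma)\;\ee^{-\sum_iv(\gamma_i)-\sum_{i<j}v(\gamma_i,\gamma_j)} .
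\]
By the Mayer expansion (see \cite{Ue}), the part of $\Phi$ of degree $2k$ is
\begin{equation}\label{mayer}
\frac1{k!}\sum_{l\ge0}\frac1{l!}\int\mu_f^{\otimes k}\otimes\mu_\circ^{\otimes l}(\dd\gamma)\;\ee^{-\sum_iv(\gamma_i)}\,\varphi(\gamma_1,\dots,\gamma_{k+l}),
\end{equation}
provided that the series converges absolutely. Here $\varphi$ is the sum over connected graphs of $\prod_{\{i,j\}}(\ee^{-v(\gamma_i,\gamma_j)}-1)$. Since $v\ge0$, Penrose's tree-graph inequality bounds $|\varphi|$ by the sum over trees of $\prod_{\{i,j\}}v(\gamma_i,\gamma_j)$.

Fix one endpoint of $\gamma_1$ and sum over the translations of the other paths, starting from the leaves of the tree. An edge $\{i,j\}$ yields the factor $\lambda T_iT_j$. With $N=k+l\ge2$, Cayley's formula gives
\[
\sum_{\text{trees}}\prod_{\{i,j\}}T_iT_j=\Big(\sum_iT_i\Big)^{N-2}\prod_iT_i\le C^N(N-2)!\prod_iT_i\,\ee^{\kappa T_i/2}.
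\]
The remaining integral over each path is bounded by $\nu\sum_T\jp T\ee^{-\kappa T/2}\le C$. For $k\ge2$ and small $\lambda$, the sum in Lemma \ref{cumulants} with $m=2k$ is therefore at most
\[
C^kk!\sum_{l\ge0}\frac{(k+l)!}{l!}\,(C\lambda)^{k+l-1}\le C^k(k!)^2\lambda^{k-1}\le\lambda(Cm)^m .
\]
For $k=1$, the terms with $l\ge1$ are $O(\lambda)$ in $\ell^1$. The term $l=0$ differs from $c^0(x-y)=\int\mu_{x,y}$ by at most $\lambda\nu\sum_TT^2\ee^{-\kappa T}\le C\lambda$ in $\ell^1$. Finally, the mean displacement of a path of duration $T$ is at most $2dT$. Inserting it in \eqref{mayer} gives the bound on the first moment of $c$. \qed

\end{document}
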